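\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\g}{\mathfrak g}\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\bk}{\mathbf k}\newcommand{\bq}{\mathbf q}

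\title{A flow approach to an asymptotically free\\ generalized KPZ system in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct continuum limits of the stochastic harmonic map heat flow from $\T^2$ to $SO(n)$, a scaling critical system of generalized KPZ equations, for every sufficiently large fixed $n$. The limits are taken along subsequences and exist up to an almost surely positive time. They are non-Gaussian and have the logarithmic short distance behaviour predicted by asymptotic freedom. The main step is to build a flow of effective forces whose tail bounds are uniform in $n$, while its beta function grows linearly in $n$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We study the system
\begin{equation}\label{eq:formal}
(\partial_t-\Delta)g=-\sum_{i=1,2}\partial_ig\,g^{-1}\partial_ig+\sigma\,g\,\zeta\,,\qquad g(0,\cdot)=I\,,
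\end{equation}
for an unknown $g:\R_+\times\T^2\to SO(n)$. The Lie algebra $\g=\mathfrak{so}(n)$ carries the inner product $\langle X,Y\rangle=\frac12\operatorname{tr}X^TY$, and $\zeta$ is a $\g$-valued space-time white noise. Formally, \eqref{eq:formal} is the Langevin dynamic of the two-dimensional principal chiral model, a nonlinear sigma model often used as a simpler analogue of four-dimensional Yang--Mills theory.

\begin{assumption}
We regularize $\zeta$ with a smooth function $\varrho$ on $\R^{1+2}$ of integral one, supported in $[-1,1]^3$ and invariant in space under the symmetries of the square. We also fix a smooth $\vartheta:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.
\end{assumption}

Equation \eqref{eq:formal} is a system of generalized KPZ (gKPZ) equations. When such equations are subcritical, regularity structures provide a local theory \cite{Hai14,BCCH21}. This covers the analogue of \eqref{eq:formal} in one space dimension \cite{BGHZ22}. Renormalization group methods were introduced in \cite{Kup16,KM17,Duc21}, and Chandra and Ferdinand \cite{CF24} extended the flow of \cite{Duc21} to the non-polynomial scalar gKPZ equation. Global solutions of subcritical scalar equations were obtained in \cite{ES26,SS26}. All of these results need the regularity exponent $\alpha$ of the solution to be positive. For \eqref{eq:formal} one has $\alpha=0$.

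Much less is known at criticality. Weak coupling limits have been found for the KPZ equation \cite{CD20,CSZ20}, nonlinear heat equations \cite{DG22}, the anisotropic KPZ equation \cite{CET23} and the linear Anderson model \cite{GR26,DS26}. For Burgers equations with a Gaussian invariant measure there are Gaussian limits at fixed coupling \cite{CMT25,CKM26}. The critical stochastic heat flow \cite{CSZ23} and the critical KPZ process \cite{B26} are non-Gaussian, and both are built from the linear multiplicative heat equation. Convex integration yields non-unique solutions of some critical equations \cite{HZZ22}.

For sigma models, Polyakov \cite{Pol75} predicted \emph{asymptotic freedom}: a non-trivial continuum limit should exist if $\sigma^2$ vanishes like a specific multiple of $1/\log(1/\eps)$, where $\eps$ is the cutoff. See also \cite{Fri85}, and \cite{BJY80} for the dynamics. Rigorous work on the equilibrium problem includes a hierarchical model \cite{GK86} and large $N$ models with a fixed cutoff \cite{Kop99}. We know of no earlier construction of a non-trivial continuum limit of \eqref{eq:formal} for any $n\geq3$.

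\subsection{Main results}

Write $f^r_z$ for the parabolic rescaling of $f$ to scale $r$ around $z$, with its integral preserved, and $f^r=f^r_0$. The regularized equation is
\begin{equation}\label{eq:reg}
(\partial_t-\Delta)g_\eps=-\sum_{i=1,2}\partial_ig_\eps\,g_\eps^{-1}\partial_ig_\eps+\sigma\,\vartheta(2-t/\eps^2)\,g_\eps\,(\varrho^\eps*\zeta)\,,\qquad g_\eps(0,\cdot)=I\,.
\end{equation}
The factor $\vartheta$ switches the noise on over one correlation time. There is no counterterm. Set
\[
\beta=\frac{n-2}{8\pi}\,,\qquad\gamma=\frac{n-1}{n-2}\,.
\]

\begin{theorem}\label{thm:main}
There is $n_0$ such that for each $n\geq n_0$ there are $C,\sigma_*>0$ with the following property. For every $\sigma\in(0,\sigma_*)$ one can choose a cutoff $\eps=\eps(\sigma)$ and a random time $T_\sigma\in[0,1]$ such that
\[
|\sigma^{-2}-\beta\log(1/\eps)|\leq C\sigma^{-1}\,,\qquad\P(T_\sigma<t)\leq C(t+\eps^2)\quad\text{for all }t>0\,,
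\]
and \eqref{eq:reg} has a smooth solution on $[0,2T_\sigma]\times\T^2$. Moreover, with
\[
\Phi_\sigma=(\log1/\eps)^\gamma\,\vartheta(t/T_\sigma)\,g_\eps\,,
\]
the laws of $(T_\sigma,\Phi_\sigma)$ are tight in $[0,1]\times H^{-3}_{\rm loc}((0,\infty)\times\T^2)$.
\end{theorem}

Here $\Phi_\sigma=0$ if $T_\sigma=0$. Every limit point $(T,\Phi)$ as $\sigma\downarrow0$ satisfies $\P(T<t)\leq Ct$. The next result describes $\Phi$ at short distances. Let $G$ be the heat kernel on $\R^{1+2}$. If $\int f_0=0$, the pairing $\langle G*\zeta,f_0\rangle$ with white noise on $\R^{1+2}$ is a well-defined, $\g$-valued Gaussian variable.

\begin{theorem}\label{thm:short}
Let $(T,\Phi)$ be a limit point as $\sigma\downarrow0$. Let $f_1,f_0\in C_c^\infty(\R^{1+2})$ have integrals $1$ and $0$. As $r\downarrow0$, the following holds locally uniformly in $z=(t,x)$ with $t>0$.
\begin{enumerate}
\item[(i)] $\E\big[\mathbf 1_{T>2t}\operatorname{dist}\big((\log1/r)^{-\gamma}\langle\Phi,(f_1)^r_z\rangle,\,SO(n)\big)\big]\to0$.
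\item[(ii)] The law of $(\log1/r)^{1/2-2\gamma}\langle\Phi,(f_1)^r_z\rangle^T\langle\Phi,(f_0)^r_z\rangle$ is within L\'evy--Prokhorov distance $\P(T\leq2t)+o(1)$ of the law of $\beta^{-1/2}\langle G*\zeta,f_0\rangle$.
\end{enumerate}
\end{theorem}

Thus the bare noise vanishes, but $\Phi$ is driven at scale $r$ by a noise of variance $1/(\beta\log(1/r))$.

\begin{corollary}\label{cor:ng}
Almost surely, $\Phi$ is not a measure on any non-empty open subset of $(0,T/2)\times\T^2$. If $\P(T>2t_1)>0$, no Gaussian random distribution coincides with $\Phi$ on $(0,t_1)\times\T^2$ on the event $\{T>2t_1\}$.
\end{corollary}

\begin{proof}[Proof of the main results]
Sections~\ref{sec:31} and~\ref{sec:32} deduce Theorem~\ref{thm:main} from Theorems~\ref{thm:flow} and~\ref{thm:layer}. Section~\ref{sec:33} then proves Theorem~\ref{thm:short} and Corollary~\ref{cor:ng}. Theorems~\ref{thm:flow} and~\ref{thm:layer} are proved in Sections~\ref{sec:4} and~\ref{sec:5}.
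\end{proof}

\begin{remark}
We do not prove that the limit point is unique, so this is an existence theory and not yet well-posedness. The initial condition is constant, $n_0$ is not explicit, and we make no claim about long times or the equilibrium measure. The rank $n$ is fixed throughout: no limit $n\to\infty$ is taken.
\end{remark}

\subsection{The flow approach}

As in \cite{Kup16,Duc21,CF24}, we follow an effective equation as the scale grows. In terms of $A_\mu=g^{-1}\partial_\mu g$ it reads $A_0-\nu\,\partial_iA_i=F[A]$, where the \emph{force} $F$ is a random local functional. One step of the flow is a substitution $g=\psi e^v$, as in \cite{Pol75}, which removes the small scales of $F$ to first order. The error is not solved for, but kept in the new force. This is related to the approximate flows of \cite{GR23,CF24}, and it keeps the range of dependence finite.

At criticality, every term of the expansion in the noise has the same scaling, so truncating the expansion does not give an irrelevant remainder. We instead control $F$ as a holomorphic function of $A$, in the spirit of \cite{BK91,Kup16}. Only the strength $\sigma_k$ of the effective noise at step $k$ needs precise control. For this we use a flow of cumulants, an idea taken from \cite{Duc21}.

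The main obstacle is that of large fields. There are $r^{-4}$ space-time cells at scale $r$. In each of them the force is too large for the substitution with probability $e^{-c_1/\sigma_k^2}$, and $\sigma_k^{-2}\approx\beta\log(1/r)$. Large fields are therefore absent at all small scales if $c_1\beta$ is large enough. We show that $c_1$ can be chosen independently of $n$, whereas $\beta$ grows linearly in $n$. This is a rigorous version of the suppression of instantons at large rank \cite{Wit79}. The typical size of the force does grow with $n$. We separate it from the tail by estimating linear functionals of the force first, and passing to its norm only for high moments.

\subsection{Notations}

For $z=(t,x)$ we set $|z|=|t|^{1/2}\vee|x_1|\vee|x_2|$, $rz=(r^2t,rx)$ and $f^r_z=r^{-4}f(r^{-1}(\cdot-z))$. The corresponding balls are $B_r(z)$. We write $\partial_0=\partial_t$, and a repeated index $i\in\{1,2\}$ is summed. The space $\cC^a$ is the closure, in the parabolic H\"older norm, of the smooth functions $\R^{1+2}\to\g_{\mathbb C}$ with bounded derivatives. We fix a smooth $\chi\geq0$ of integral one, supported in $B_{1/2}$, with $\chi(0)>0$ and the symmetries of the square. We set $\chi_y=\chi(\cdot-y)$. A random field has \emph{finite range} if its restrictions to sets at distance more than $10$ are independent.

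There are parameters $\Theta$, $L$ and $n$ (large), and $\eta$ and $\sigma_*$ (small). They are chosen in the order $\Theta,L,\eta,n,\sigma_*$. Constants $C$ depend on none of them, and constants $C_L$ depend only on $L$. \emph{Neither depends on $n$.} The constants in $\lesssim$ and $O(\cdot)$ may depend on $\Theta,L,\eta,n$, but not on $\sigma$ or the step $k$. They depend on $\sigma_*$ only in Section~\ref{sec:3}.

\section{Setting up the flow approach}

\subsection{Effective forces and the elementary step}

A \emph{connection} is an element $A=(A_0,A_1,A_2)$ of $\cC^{1/2}\times\cC^{3/2}\times\cC^{3/2}$. An $SO(n)$-valued function $\psi$ defines the connection $A(\psi)_\mu=\psi^{-1}\partial_\mu\psi$. For $v\in\cC^{5/2}$ we put
\begin{equation}\label{eq:gauge}
A^v_\mu=e^{-v}A_\mu e^v+e^{-v}\partial_\mu e^v=A_\mu+\partial_\mu v+[A_\mu,v]-\tfrac12[v,\partial_\mu v]+\tfrac12[[A_\mu,v],v]+\cdots,
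\end{equation}
where the omitted terms are at least cubic in $v$. Then $A(\psi e^v)=A(\psi)^v$. We also put $A_L=(L^{-2}A_0,L^{-1}A_1,L^{-1}A_2)(L^{-1}\cdot)$, so that $\|A_L\|\leq CL^{-1}\|A\|$.

\begin{definition}
A \emph{force} is a bounded holomorphic map $F:\{\|A\|<\eta\}\to\cC^{1/2}$ such that $F[A](z)$ depends only on the restriction of $A$ to $B_3(z)\cap\{t'\leq t\}$. Forces form a Banach space $\cF$ under
\[
\|F\|=\sup_z\|F\|_z\,,\qquad\|F\|_z=\sup_A\|F[A]\|_{\cC^{1/2}(B_1(z))}\,.
\]
We also write $\|F\|_z^*=\sup_{y\in B_{5L}(Lz)}\|F\|_y$ and $\cE_{\nu,F}[A]=A_0-\nu\,\partial_iA_i-F[A]$.
\end{definition}

After rescaling by $\eps$, equation \eqref{eq:reg} becomes $\cE_{1,F}[A(g)]=0$ on a torus of side $1/\eps$. Here $F=\sigma\vartheta(2-t)\xi$ and $\xi=\varrho*\zeta$.

Let $\nu\in[\frac12,2]$ and $\cL_\nu=\partial_t-\nu\Delta$. Fix a kernel $\Gamma_1$ with the symmetries of the square, supported in $B_{1/2}\cap\{t\geq0\}$. We require that $\Gamma_1-G$ be smooth and that $\Gamma_1$ annihilate polynomials of degree at most $40$. Such a kernel is obtained by cutting off $G$ and adding a smooth function. Set
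\[
\Gamma_\nu(t,x)=\Gamma_1(\nu t,x)\,,\qquad\varphi_\nu=\delta-\cL_\nu\Gamma_\nu\,.
\]
The function $\varphi_\nu$ is smooth, supported in $B_1\cap\{t\geq0\}$, and reproduces the same polynomials. By the Schauder estimate, $\Gamma_\nu$ and $\partial_\nu\Gamma_\nu$ map $\cC^{1/2}$ to $\cC^{5/2}$. Their norms do not depend on $n$, because the kernels are scalar.

\begin{definition}
Let $SF[A](z)=L^2F[A_L](Lz)$ and $\cT F=\varphi_\nu*SF$. With $v=\Gamma_\nu*SF[A]$, set
\begin{align*}
\cR F[A]&=\cT F[A]+SF[A^v]-SF[A]-\cN(A,v)\,,\\
\cN(A,v)&=(A_0^v-A_0-\partial_tv)-\nu\,\partial_i(A_i^v-A_i-\partial_iv)\,.
\end{align*}
\end{definition}

Since $\cL_\nu v=SF[A]-\cT F[A]$, we have the exact identity
\begin{equation}\label{eq:exact}
L^2\,\cE_{\nu,F}[(A^v)_L](Lz)=\cE_{\nu,\cR F}[A](z)\,.
\end{equation}

\begin{lemma}\label{lem:R}
The map $\cR$ is holomorphic from $\{\|F\|<\eta/C_L\}$ to $\cF$. Its Taylor coefficients in $\cR F=\cR_1F+\cR_2(F,F)+\cdots$ are Lipschitz in $\nu$, and
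\begin{equation}\label{eq:R1}
\cR_1F[A]=\cT F[A]-[A_0,v]+\nu\,\partial_i[A_i,v]\,.
\end{equation}
We have $\|\cR_1-\cT\|\leq C_L\eta$. For $\|F\|\leq C\eta^2$ we have $\|\cR F-\cR_1F\|\leq C_L\eta^{-1}\|F\|^2$. These bounds also hold locally, with $\|\cdot\|_z$ on the left and $\|F\|^*_z$ on the right.
\end{lemma}

\begin{proof}
The map $SF$ is defined for $\|A\|<2\eta$ and bounded there by $C_L\|F\|$. Hence $\|v\|\leq C_L\|F\|$. Since $|[X,Y]|\leq C|X||Y|$, the series \eqref{eq:gauge} converges. It gives $\|A^v-A\|\leq C\|v\|$ and $\|\cN(A,v)\|\leq C(\eta+\|v\|)\|v\|$. So $\cR F$ is defined and bounded by $C\eta$ on the stated ball, and the claims follow from Cauchy's estimates.

The value $\cR F[A](z)$ involves $A$ only in the past of $z$ within distance $1+6/L$. It involves $F$ only at points $Ly$ with $y\in B_2(z)$ in the past of $z$. Multiplying $F$ by a cutoff gives the local bounds.
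\end{proof}

\subsection{Coordinates for the flow}

Space-time translations, the symmetries of the square and conjugation by $\mathrm O(n)$ act on forces. We choose the H\"older norms to be invariant. All our operations commute with these actions. We call a force \emph{symmetric} if it is invariant, and a random force symmetric if its law is invariant. By locality, derivatives of a force can be evaluated on polynomial connections.

\begin{lemma}\label{lem:marg}
Let $F$ be a symmetric force. Then $F[0]=0$. There is $m(F)=(m_0,m_1)$, with $|m|\leq C\|F\|/\eta$, such that $\mathrm DF[0]A=m_0A_0+m_1\partial_iA_i$ whenever $A_0$ is constant and $A_1,A_2$ are affine functions of $x$. Moreover $m(\cR_1F)=m(F)$. If $m(F)=0$, then $\|\cT F\|\leq CL^{-1/2}\|F\|$.
\end{lemma}

\begin{proof}
By the invariant theory of $\mathrm O(n)$, the space $\g$ has no non-zero invariant vector. Its equivariant endomorphisms are scalars, and its equivariant bilinear maps are multiples of the bracket. Together with the symmetries of the square, this gives $F[0]=0$ and the form of $\mathrm DF[0]$. On a constant connection with $A_0=0$, the form $\mathrm D^2F[0]$ is a multiple of $[A_1,A_2]$. This is odd under a reflection, so it vanishes.

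The map $\cT$ preserves $m$, and the brackets in \eqref{eq:R1} are at least quadratic in $A$. Hence $m(\cR_1F)=m(F)$.

Finally, near any point $y$ the connection $A_L$ has norm at most $CL^{-1}\eta$. It is within $CL^{-2}\eta$ of a constant connection with $A_0=0$, and within $CL^{-5/2}\eta$ of a connection as in the statement. If $m(F)=0$, expanding $F$ to second order gives $|F[A_L](y)|\leq CL^{-5/2}\|F\|$. The factor $L^2$ in $S$ leaves $L^{-1/2}$.
\end{proof}

Our random forces will be only locally bounded. We truncate them by
\[
F^\flat=\int\vartheta(\eta^{-2}\|F\|_y)\,\chi_yF\,dy\,.
\]
Then $\|F^\flat\|\leq C\eta^2$ and $\|F^\flat\|_z\leq C\|F\|_z$. Also $F^\flat=F$ at $z$ if $\|F\|_y\leq\eta^2$ for $y\in B_{1/2}(z)$.

\begin{definition}\label{def:flow}
On $\R^{1+2}$, let $F_0=\sigma\xi$ and $\nu_0=1$. Given $(\nu_k,F_k)$, use $\nu=\nu_k$ to define
\begin{gather*}
q_k=(\cR-\cR_1)(F_k^\flat)\,,\qquad F_k^\sharp=\cR_1F_k+q_k\,,\qquad(m_0,m_1)=m(\E F_k^\sharp)\,,\\
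F_{k+1}[A]=\frac{F_k^\sharp[A]-m_0A_0-m_1\partial_iA_i}{1-m_0}\,,\qquad\nu_{k+1}=\frac{\nu_k+m_1}{1-m_0}\,.
\end{gather*}
The \emph{effective noise} is $a_k=F_k[0]$. Its strength $\sigma_k$ is defined by $\sigma_k^2=D(a_k,a_k)$, where
\[
D(X,X')=\frac1{\dim\g}\int\E\langle X(0),X'(z)\rangle\,dz\,.
\]
\end{definition}

The equations given by $(\nu_k,F_k^\sharp)$ and $(\nu_{k+1},F_{k+1})$ differ by a constant factor, and $m(\E F_k)=0$. By induction, $F_k$ is symmetric, has finite range, and is real on real connections. Each $\chi_yF_k$ is a continuous function of $y$ and of the noise in a bounded set. Expectations can thus be taken as Bochner integrals.

We also follow the local averages of $g$. An \emph{observable} $Y$ is defined like a force, but takes values in bounded continuous matrix-valued functions, with the supremum of the Frobenius norm. Let $\Pi_A(z,y)$ be the path-ordered exponential of $A$ along the segment from $z$ to $y$. It equals $\psi(z)^{-1}\psi(y)$ if $A=A(\psi)$. With $v=\Gamma_\nu*SF[A]$, set
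\[
\cQ(F)Y[A](z)=\int\varphi_1(z-y)\,\Pi_A(z,y)\,e^{v(y)}\,Y[(A^v)_L](Ly)\,dy\,.
\]
We define $Y_0=I$, $Z_0=1$ and $Z_{k+1}Y_{k+1}=Z_k\,\cQ(F_k^\flat)Y_k$. The number $Z_{k+1}$ is fixed by $\E Y_{k+1}[0]=I$, which is possible by conjugation invariance. The pair $(F_k,Y_k)$ has finite range.

On observables with $Y[0]=0$, the operator $\cQ(0)$ has norm at most $CL^{-1}$. Hence $Y_*=\lim_M\cQ(0)^MI$ exists. By construction,
\begin{equation}\label{eq:Ystar}
\psi\,Y_*[A(\psi)]=\big(\varphi_1*\varphi_1^{1/L}*\varphi_1^{1/L^2}*\cdots\big)*\psi\,.
\end{equation}

\subsection{Estimates for the stochastic objects}

For a random force or observable we write $\|F\|_{L^p}=\sup_z(\E\|F\|_z^p)^{1/p}$.

\begin{theorem}\label{thm:flow}
One can choose $L$, $\eta$ and $c_1>0$, independently of $n$, such that the following holds for each $n\geq3$, all small enough $\sigma_*$ and all $\sigma<\sigma_*$. The flow is defined up to $K=\min\{k:\sigma_k\geq\sigma_*\}$, which is finite. For $k\leq K$:
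\begin{enumerate}
\item[(a)] $\P\big(\sup_{y\in B_1(z)}\|F_k\|_y>\eta^2\big)\leq e^{-c_1/\sigma_k^2}$ and $\|F_k\|_{L^{100}}\lesssim\sigma_k$.
\item[(b)] $\|Y_k-\E Y_k\|_{L^4}\lesssim\sigma_k$ and $\|\E Y_k-Y_*\|\lesssim2^{-k}+\sigma_k^2$.
\item[(c)] $\nu_k=1+O(\sigma_k)$ and $Z_k=(\sigma/\sigma_k)^{2\gamma}(1+O(\sigma_k))$. If $k<K$, then $m_0,m_1=O(\sigma_k^2)$ and
\[
\sigma_{k+1}^{-2}=\sigma_k^{-2}-\beta\log L+O\big(\sigma_k+(3/4)^k\big)\,.
\]
\end{enumerate}
\end{theorem}

For the initial value problem, start from $F_0^+=\sigma\vartheta(2-t)\xi$ and $Y_0^+=I$. Apply the same recursion, \emph{with the numbers $m$, $\nu_k$, $Z_k$ of the stationary flow}. After each step, multiply the force by $\theta(t)=\vartheta(1-t)$. By induction and locality,
\begin{equation}\label{eq:support}
(F_k^+,Y_k^+)=(F_k,Y_k)\ \text{ for }t\geq10\,,\qquad F_k^+[0]=0\ \text{ for }t\leq0\,,\qquad F_k^+=0\ \text{ for }t\leq-1\,.
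\end{equation}

\begin{theorem}\label{thm:layer}
With a suitable choice of the parameters, Theorem~\ref{thm:flow}(a) also holds for $F_k^+$.
\end{theorem}

\section{Pathwise analysis}\label{sec:3}

Set $\eps=L^{-K}$ and $\ell_k=L^{k-K}$. Summing Theorem~\ref{thm:flow}(c) from $k$ to $K$ gives, for $\sigma_*$ small,
\begin{equation}\label{eq:run}
\sigma_k^{-2}\geq\tfrac12\beta\log(1/\ell_k)\,,\qquad\sigma_k^{-2}=\beta\log(1/\ell_k)+O(\sigma_k^{-1})\,.
\end{equation}
The case $k=0$ is the first assertion of Theorem~\ref{thm:main}. We choose $n_0$ so that $c_1\beta\geq12$ for $n\geq n_0$.

We now build $F_k^+$ and $Y_k^+$ from the noise on the torus, keeping the deterministic numbers of the planar flow. These fields have period $1/\ell_k$ in space. Their values at $z$ involve the noise only in $B_{10L^k}(L^kz)$. So for $k\leq K-2$ they have the planar law on every ball of radius $1/(4\ell_k)$.

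\subsection{Construction of the solution}\label{sec:31}

For $2\leq j\leq K$, let $\Omega_j$ be the event that $\|F_k^+\|_y\leq\eta^2$ for all $k\leq K-j$ and all $y$ with time coordinate at most $3L^{-2j}\ell_k^{-2}$. These events increase with $j$. By Theorem~\ref{thm:layer} and \eqref{eq:run},
\[
\P(\Omega_j^c)\leq C\sum_{k\leq K-j}\ell_k^{-4}\,\ell_k^{c_1\beta/2}\leq CL^{-2j}\,.
\]
Let $T_\sigma=L^{-2j}$ for the least $j$ such that $\Omega_j$ occurs, and $T_\sigma=0$ if there is none. This gives the bound on $\P(T_\sigma<t)$ in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:sol}
On $\Omega_j$ there are periodic $SO(n)$-valued functions $\psi_k$, $k\leq K-j$, equal to $I$ for $t\leq0$, with the following properties. The connection $A^k=A(\psi_k)$ satisfies $\|A^k\|\leq\eta/2$ and solves $\cE_{\nu_k,F_k^+}[A^k]=0$ for $t\leq2L^{-2j}\ell_k^{-2}$. For $k<K-j$,
\begin{equation}\label{eq:down}
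\psi_k(Lz)=\psi_{k+1}(z)\,e^{v_{k+1}(z)}\,,\qquad v_{k+1}=\Gamma_{\nu_k}*S(F_k^{+\flat})[A^{k+1}]\,.
\end{equation}
Finally, $\mathbf 1_{\Omega_j}\|A^k\|_{B_5(z)}$ is $O_j(\sigma_k)$ in $L^{100}(\P)$, uniformly in $z$.
\end{proposition}

\begin{proof}
For $k=K-j$ we look for $\psi_k=e^u$. Its connection is $0^u$, the transform \eqref{eq:gauge} of $A=0$. We solve
\[
u=\cL_{\nu_k}^{-1}\big[\vartheta(t-1)\big(F_k^{+\flat}[0^u]-\cN(0,u)\big)\big]
\]
among real periodic $u\in\cC^{5/2}$ that vanish for $t\leq0$ and have norm at most $\eta^{3/2}$. For such $u$, the source is supported in $0\leq t\leq3$, by \eqref{eq:support} and causality. It has size at most $C\eta^2$ and Lipschitz constant at most $C\eta$. By the Schauder estimate the map is a contraction, whatever the period. The fixed point solves the required equation for $t\leq2$.

Define the remaining $\psi_k$ by \eqref{eq:down}. Then $A^k=((A^{k+1})^{v_{k+1}})_L$, so
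\[
\|A^k\|\leq CL^{-1}(\|A^{k+1}\|+C_L\eta^2)\leq\eta/2\,.
\]
Causality gives $\psi_k=I$ for $t\leq0$, and there the equation is trivial. For positive times in the stated range, the truncation and the cutoff $\theta$ have no effect. Thus \eqref{eq:exact} transfers the equation from level $k+1$ to level $k$.

The local form of the last bound is $\|A^k\|_{B_5(Lz)}\leq\frac12\|A^{k+1}\|_{B_5(z)}+C_L\|F_k^+\|^*_z$. Iterating it, and using $\sigma_{k+l}\lesssim(1+l)^{1/2}\sigma_k$, proves the last claim.
\end{proof}

In particular $g_\eps=\psi_0(\eps^{-1}\cdot)$ is a classical solution of \eqref{eq:reg} up to time $2L^{-2j}$. It is smooth and unique by standard parabolic theory.

\subsection{Tightness of the solution}\label{sec:32}

On $\Omega_j$, set $\Phi^0=(\log1/\eps)^\gamma\psi_0(\eps^{-1}\cdot)$ and $\Phi^{k+1}=\varphi_1^{\ell_{k+1}}*\Phi^k$. The definition of $\cQ$ and \eqref{eq:down} give, by induction,
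\begin{equation}\label{eq:block}
\Phi^k(\ell_kz)=Z_k'\,\psi_k(z)\,Y_k^+[A^k](z)\,,\qquad Z_k'=(\log1/\eps)^\gamma Z_k\,.
\end{equation}
By Theorem~\ref{thm:flow}(c) and \eqref{eq:run}, $Z_k'=(\log1/\ell_k)^\gamma(1+O(\sigma_k))$. Theorem~\ref{thm:flow}(b) and \eqref{eq:support} then yield
\begin{equation}\label{eq:L1}
\E\,\mathbf 1_{\Omega_j}|\Phi^k(z)|\lesssim(\log1/\ell_k)^\gamma\qquad\text{if }t\geq10\,\ell_k^2\,.
\end{equation}
For a test function $h$, writing $\check\varphi(z)=\varphi(-z)$,
\begin{equation}\label{eq:tele}
\langle\Phi^0,h\rangle=\langle\Phi^k,h\rangle+\sum_{l<k}\big\langle\Phi^l,\,h-\check\varphi_1^{\ell_{l+1}}*h\big\rangle\,.
\end{equation}
Fix $0<t_0<2$, and let $k\leq K-j$ be maximal with $20\,\ell_k^2\leq t_0$. If there is no such $k$, then $\eps$ is bounded below and there is nothing to prove. For $h$ supported in $[t_0,2]\times\T^2$, the $l$-th test function in \eqref{eq:tele} is $O(\ell_l\|h\|_{C^1})$. So \eqref{eq:L1} bounds the expected norm of $\mathbf 1_{\Omega_j}\Phi^0$ in the dual of these $C^1$ functions, uniformly in $\sigma$. Such bounds give compactness in $H^{-3}_{\rm loc}$. Combined with the tail bound for $T_\sigma$, this proves Theorem~\ref{thm:main}.

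\subsection{The solution at short distances}\label{sec:33}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
The event $\{T_\sigma>2t\}$ is a finite union of events $\{T_\sigma=L^{-2j}\}$, and we work on one of them. Error terms are measured in $L^1(\P)$ or $L^2(\P)$ on that event. The symbol $o(1)$ refers to $\sigma\to0$ followed by $r\to0$. All bounds are locally uniform in $z$.

Put $\lambda=\log(1/r)$. Choose $k$ and $M$ with
\[
R:=r/\ell_k\in[\lambda^{1/40},L\lambda^{1/40})\,,\qquad L^M\in[R^2,LR^2)\,.
\]
By \eqref{eq:run}, each of $\sigma_k,\dots,\sigma_{k+M}$ equals $(1+o(1))(\beta\lambda)^{-1/2}$. We use the coordinates of level $k$, centred at $z$. All points that occur lie beyond the initial layer.

Let $h\in\{f_0,f_1\}$. Since $\varphi_1$ reproduces polynomials of degree $40$, \eqref{eq:block}--\eqref{eq:tele} give
\[
\langle\Phi_\sigma,h_z^r\rangle=Z_k'\big(\langle\psi_kY_k[A^k],h^R\rangle+O(\lambda^{-1})\big)\,,\qquad Z_k'=(1+o(1))\lambda^\gamma\,.
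\]
Let $V_k=Y_k-\E Y_k$. Theorem~\ref{thm:flow}(b) and the local bound on $A^k$ give $Y_k[A^k]=Y_*[A^k]+V_k[0]+O(\lambda^{-1})$. By \eqref{eq:Ystar}, we have $\langle\psi_kY_*[A^k],h^R\rangle=\langle\psi_k,h^R\rangle+O(\lambda^{-1})$.

Next we apply \eqref{eq:down} $M$ times. Let $U\in SO(n)$ be the value of $\psi_{k+M}$ at the centre. On the support of $h^R$, the function $\psi_{k+M}$ equals $U+O(\lambda^{-1/2}R^{-1})$. At each level $l$ involved, the bounds on $F_l$, $A^{l+1}$, $m$ and $\nu_l$ give
\[
v_{l+1}=\Gamma_1*Sa_l+O(\lambda^{-1})\,,\qquad a_{l+1}=\varphi_1*Sa_l+O(\lambda^{-1})\,.
\]
The errors have finite range in the second identity, and we may also bound them crudely: iterating over $M$ levels multiplies their size by at most $CML^{2M}=O(MR^4)$. Since $R^4\lesssim\lambda^{1/10}$, we obtain
\[
U^{-1}\psi_k=I+u+o(\lambda^{-1/2})\,,\qquad u=\Gamma_{(0,M]}*a_k=O(M\lambda^{-1/2})\,,
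\]
with the kernel $\Gamma_{(0,M]}$ of Appendix~\ref{app} for $\nu=1$. By finite range, $\langle\psi_kV_k[0],h^R\rangle=U\langle V_k[0],h^R\rangle+o(\lambda^{-1/2})=o(\lambda^{-1/2})$. Altogether,
\begin{equation}\label{eq:local}
\langle\Phi_\sigma,h^r_z\rangle=Z_k'\,U\Big(I{\textstyle\int}h+\langle u,h^R\rangle+o(\lambda^{-1/2})\Big)\,.
\end{equation}
Taking $h=f_1$ proves (i), by Fatou's lemma.

For (ii), the factor $U$ cancels. It remains to find the limit law of $\lambda^{1/2}\langle u,f_0^R\rangle$, which is defined on the whole probability space. We have $\langle u,f_0^R\rangle=R^{-2}\int a_k(y)H_R(R^{-1}y)\,dy$ for a scalar kernel $H_R$. Since $\int f_0=0$, the function $\hat G\hat f_0$ is in $L^1\cap L^2$. As $L^M/R\to\infty$, Lemma~\ref{lem:kernel} shows that $H_R\to\check G*f_0$ in $H^1\cap L^\infty$.

The field $a_k/\sigma_k$ is stationary, has finite range and has bounded third moments. By conjugation invariance its integrated covariance is the identity. The central limit theorem under local dependence \cite{CS04} therefore shows that $\sigma_k^{-1}\langle u,f_0^R\rangle$ converges in law to $\langle G*\zeta,f_0\rangle$.
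\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ng}]
Let $X_r(z)=(\log1/r)^{-\gamma}\langle\Phi,(f_1)_z^r\rangle$. By (i), $|X_r|\to\sqrt n$ in $L^1$ on every closed ball in $\{0<t<T/2\}$, in probability. So the mollifications of $\Phi$ are almost surely unbounded in $L^1$ on each such rational ball. This proves the first claim.

Suppose that $\Phi$ coincides with a Gaussian distribution on $E=\{T>2t_1\}$. Then $X_r(z)$ coincides on $E$ with a Gaussian matrix, whose mean we call $\bar X_r(z)$. If a Gaussian vector has variance $s^2$ in some direction, its squared norm lies in a given interval of length $\delta$ with probability at most $C\sqrt\delta/s$. So (i) forces the variance to vanish, and $X_r-\bar X_r\to0$ on $E$, locally uniformly in $z$.

The law of $(T,\Phi)$ is invariant under conjugation. Hence $\bar X_r(z)$ is within $o(1)$ of $\{I,-I\}$. By continuity, the sign is constant on a ball. For $h$ of integral one supported in this ball, $|\langle X_r,h\rangle|\to\sqrt n$ on $E$. But $\langle X_r,h\rangle\to0$, because $\Phi$ is a distribution.
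\end{proof}

\section{Probabilistic analysis}\label{sec:4}

We prove Theorem~\ref{thm:flow}. Put $s_k=\max_{j\leq k}\sigma_j$. In Sections~\ref{sec:41}--\ref{sec:43} we assume that $s_k\leq2\sigma_*$ and that $\nu_j\in[\frac12,2]$ for $j\leq k$. This is justified in Section~\ref{sec:45}. We write $F_k=\bar F_k+W_k$ with $\bar F_k=\E F_k$, so that $W_k[0]=a_k$.

Fix a cutoff $\tilde\chi$ equal to $1$ on $B_{1/2}$ and supported in $B_1$. For a local linear map $\mathcal M$ put $\mathcal M_{zy}F=\chi_z\mathcal M(\tilde\chi_yF)$, so that $\chi_z\mathcal MF=\int\mathcal M_{zy}(\chi_yF)\,dy$. For $\cT$ and $\cR_1$ the integrand vanishes unless $|y-Lz|\leq4L$. Directly from the definitions,
\begin{equation}\label{eq:cell}
\begin{gathered}
\|\cT_{zy}\|\leq CL^{-2}\,,\qquad\|(\cR_1-\cT)_{zy}\|\leq C_L\eta\,,\\
\Big\|\cT_{zy}F-L^{-2}\chi_z\,\varphi_\nu(\cdot-L^{-1}y){\textstyle\int}\tilde\chi_yF[0]\Big\|\leq CL^{-3}\|F\|\,.
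\end{gathered}
\end{equation}

\subsection{Moment bounds that are uniform in the rank}\label{sec:41}

The next lemma passes from linear functionals to norms. Only the number $N$ in it depends on $n$.

\begin{lemma}\label{lem:net}
There are $N=N(n,L)$ linear functionals $\phi_1,\dots,\phi_N$, each bounded by $\|\cdot\|_z$, such that for every force $F$
\[
\|\cT F\|_z\leq\max_{l\leq N}|\phi_l(\cT F)|+CL^{-1/2}\int_{B_3(z)}\|F\|_{Ly}\,dy\,.
\]
\end{lemma}

\begin{proof}
By Arzel\`a--Ascoli there is a finite set of connections with the following property. Each $A$ with $\|A\|<\eta$ is within $L^{-3/2}\eta$ of one of them, $A'$, in the uniform norm of $(A,\nabla A_1,\nabla A_2)$ on $B_3(z)$. Near each $y\in B_{2L}(Lz)$, the norm of $(A-A')_L$ is then at most $CL^{-5/2}\eta$. So $|F[A_L](y)-F[A'_L](y)|\leq CL^{-5/2}\|F\|_y$, and replacing $A$ by $A'$ costs only the last term.

The derivatives of $\cT F[A']$ on $B_1(z)$ are bounded by $C_L\int_{B_3(z)}\|F\|_{Ly}\,dy$. By compactness again, finitely many functionals determine its $\cC^{1/2}$ norm up to the same error.
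\end{proof}

\begin{proposition}\label{prop:mom}
There are $\Theta$, independent of $n$, and $p_0=p_0(n,L)$ such that the following holds. For all even $p\leq\eta^4/s_k^2$, all $y$ and all $\phi$ in the unit ball of $\cF^*$,
\begin{equation}\label{eq:ind}
\|\phi(\chi_yW_k)\|_{L^p}\leq\Theta s_k\sqrt p\,,\qquad\|W_k\|_{L^p}\leq\Theta^2s_k\sqrt{p+p_0}\,,\qquad\|\bar F_k\|\lesssim s_k^2\,.
\end{equation}
\end{proposition}

\begin{proof}
For $k=0$, the variable $\phi(\chi_yW_0)$ is Gaussian with variance at most $C\sigma^2$. The second bound follows by Gaussian concentration if $p_0$ is large. We also take $p_0$ even and at least $\log N$. Assume \eqref{eq:ind} up to step $k$, and write $s=s_k$.

\emph{Step 1: the remainder and the mean.} Lemma~\ref{lem:R} gives $\|q_j\|_z\leq C_L\eta^{-1}\min(\|F_j\|_z^*,\eta^2)^2$. We bound the minimum by its first entry if $2p\leq\eta^4/s^2$, and by its second entry otherwise. For all $j\leq k$ and all $p$ we obtain
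\begin{equation}\label{eq:q}
\|q_j\|_{L^p}\leq\delta\,(p+p_0)\,,\qquad\delta=C_L\Theta^4\eta^{-1}s^2\,.
\end{equation}
From now on $p\leq\eta^4/s^2$, so that $\delta p\leq C_L\Theta^4\eta\,s\sqrt p$.

By Lemma~\ref{lem:marg}, $m=O(s^2)$ and $\|\bar F_{k+1}\|\leq C(L^{-1/2}+C_L\eta)\|\bar F_k\|+O(s^2)$. This propagates the third bound in \eqref{eq:ind}.

\emph{Step 2: the effective noise.} We claim that
\begin{equation}\label{eq:noise}
\|\phi(\chi_z\cT a_k)\|_{L^p}\leq Cs\sqrt p\,,
\end{equation}
where the constant does not involve $\Theta$. By \eqref{eq:R1}, $a_{j+1}=(1-m_0)^{-1}(\cT a_j+q_j[0])$. Both terms are centred, by conjugation invariance. We iterate back to the level $j=(k-J)\vee0$, where $J=\lceil4\log(1/s)\rceil$. The factors $(1-m_0)^{-1}$ have product at most $2$. By Lemma~\ref{lem:kernel}, the variable in \eqref{eq:noise} is a sum of terms
\[
R^{-2}\int\langle\Psi(R^{-1}y),X(y)\rangle\,dy\,.
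\]
In each term, $\Psi$ is bounded and Lipschitz with constant $C$, and is supported in a ball of radius $C$. One term has $X=a_j$ and $R=L^{k+1-j}$. The others have $X=q_l[0]$ and $R=L^{k-l}$, for $j\leq l<k$.

By \eqref{eq:q} and Lemma~\ref{lem:sum}(a), the latter terms contribute at most
\[
\sum_lC\delta\big(p_0\sqrt p+L^{-2(k-l)}p\big)\leq O(Js^2)\sqrt p+C_L\Theta^4\eta\,s\sqrt p\leq s\sqrt p\,.
\]
If $j=0$, the term with $a_j$ is Gaussian with variance at most $Cs^2$. Otherwise $R\geq s^{-4}$, and we split the integral over $C(R/\ell)^4$ boxes of size $\ell=R^{1/8}$. By finite range and the definition of $\sigma_j$, the integral over one box has variance at most $C\ell^4s^2+O(\ell^3s^2)\leq C\ell^4s^2$. By \eqref{eq:ind}, its $L^p$ norm is at most $C\ell^4\Theta s\sqrt p$. The boxes split into $C$ independent families. For $p\geq4$, Lemma~\ref{lem:sum}(b) bounds the term by $Cs\sqrt p\,(1+\Theta p\ell^3/R)$. Since $p\leq s^{-2}\leq R^{1/2}$, this proves \eqref{eq:noise}.

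\emph{Step 3: linear functionals.} We have $W_{k+1}=(1-m_0)^{-1}(\cR_1W_k+q_k-\E q_k)$. Split
\[
\cR_1W_k=\cT a_k+\cT(W_k-a_k)+(\cR_1-\cT)W_k\,.
\]
By \eqref{eq:cell}, the second term is a sum over $CL^4$ cells with weights at most $CL^{-3}$. Lemma~\ref{lem:sum}(a) and the previous steps give
\[
\|\phi(\chi_zW_{k+1})\|_{L^p}\leq\big(C+CL^{-1}\Theta+C_L\Theta^4\eta\big)s\sqrt p+O(s^2)\,.
\]
This is at most $\Theta s\sqrt p$, by the order in which the parameters are chosen.

\emph{Step 4: the norm.} By \eqref{eq:cell} and Lemma~\ref{lem:sum}(a), $\|\phi_l(\cT W_k)\|_{L^p}\leq C\Theta s\sqrt p$. For $p\geq p_0$ we have $N^{1/p}\leq e$, so Lemma~\ref{lem:net} gives
\[
\|W_{k+1}\|_{L^p}\leq\big(C\Theta+CL^{-1/2}\Theta^2+C_L\Theta^4\eta\big)s\sqrt p\leq\Theta^2s\sqrt p\,.
\]
For $p<p_0$ we use the bound at $p_0$.
\end{proof}

Markov's inequality, with $p$ close to $\eta^4/(C\Theta^4s_k^2)$, now gives
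\begin{equation}\label{eq:tail}
\P\Big(\sup_{y\in B_1(z)}\|F_k\|_y>\eta^2\Big)\leq e^{-c/s_k^2}\,,\qquad\text{with }c>0\text{ independent of }n\,.
\end{equation}

\subsection{Bounds on the observable}\label{sec:42}

Write $Y_k=\bar Y_k+V_k$ with $\bar Y_k=\E Y_k$. The operator $\cQ(F)$ is holomorphic in $F$ and bounded by $C$, because the matrices that multiply $Y$ have bounded operator norm. We write $\cQ(F)=\cQ(0)+\cQ_1(F)+\cQ_2(F,F)+\cdots$. Locally,
\[
\|\cQ(F_k^\flat)-\cQ(0)\|\leq C_L\eta^{-1}\min(\|F_k\|^*_z,\eta^2)\,.
\]
Since $\Pi_A$ is within $C\eta$ of $I$, we also have $\|\cQ(0)V\|_{L^4}\leq C(L^{-1}+\eta)\|V\|_{L^4}$ for centred $V$ of finite range. The part $V-V[0]$ gains $L^{-1}$ pathwise. The average of $V[0]$ gains $L^{-2}$, by the Hilbert-valued Lemma~\ref{lem:sum}(b), applied to it and to its derivatives.

Suppose inductively that $\|\bar Y_k\|\lesssim1$ and $\|V_k\|_{L^4}\lesssim s_k$. Then $\E(\cQ(F_k^\flat)-\cQ(0))Y_k=O(s_k^2)$, and so $Z_{k+1}/Z_k=1+O(s_k^2)$. It follows that
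\[
\|V_{k+1}\|_{L^4}\leq\tfrac12\|V_k\|_{L^4}+O(s_k\|\bar Y_k\|)\,,\qquad\|\bar Y_{k+1}-Y_*\|\leq\tfrac12\|\bar Y_k-Y_*\|+O(s_k^2)\,.
\]
This closes the induction and proves Theorem~\ref{thm:flow}(b), with $s_k$ in place of $\sigma_k$.

\subsection{Cumulant analysis}\label{sec:43}

For $l=2,3,4$, let $\kappa_l(y_1,\dots,y_l)$ be the joint cumulant of $\chi_{y_1}W,\dots,\chi_{y_l}W$. We view it in the $l$-fold projective tensor power of $\cF$, so that any bounded multilinear map can be applied to it. We consider kernels that vanish when $\{y_1,\dots,y_l\}$ has diameter above $100$, with the supremum norm. The cumulant of $\cR_1W$ is
\[
(\cR_1^{\otimes l}\kappa_l)(z_1,\dots,z_l)=\int\bigotimes_j(\cR_1)_{z_jy_j}\,\kappa_l(y_1,\dots,y_l)\,dy\,.
\]
On the closed linear span of covariances of symmetric forces, $\kappa_2\mapsto D(W[0],W[0])$ extends to a linear form $D(\kappa_2)$. By \eqref{eq:R1}, it is preserved by $\cR_1^{\otimes2}$.

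\begin{lemma}\label{lem:contr}
We have $\|\cR_1^{\otimes l}\kappa\|\leq\frac12\|\kappa\|$ for $l=3,4$. The same holds for $l=2$ if $\kappa$ lies in this span and $D(\kappa)=0$.
\end{lemma}

\begin{proof}
The integral is over a region of volume $CL^4$. So \eqref{eq:cell} gives the factor $CL^{4-2l}+C_L\eta$, which settles $l\geq3$.

For $l=2$, use the last bound of \eqref{eq:cell} in both factors, and replace $\varphi_\nu(\cdot-L^{-1}y_2)$ by $\varphi_\nu(\cdot-L^{-1}y_1)$. The error is at most $(CL^{-1}+C_L\eta)\|\kappa\|$. Integration over $y_2$ now produces the integrated covariance matrix of the noise. By symmetry this matrix is $D(\kappa)\operatorname{Id}=0$.
\end{proof}

\begin{proposition}\label{prop:flow}
There are bounded functions $b,b_0,b_1,b_Z$ of $\nu$ such that, with $e_k=s_k+(3/4)^k$ and $\nu=\nu_k$,
\begin{gather*}
m_j=b_j\sigma_k^2+O(s_k^2e_k)\quad(j=0,1)\,,\qquad Z_{k+1}/Z_k=1+b_Z\sigma_k^2+O(s_k^2e_k)\,,\\
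D(F_k^\sharp[0],F_k^\sharp[0])=\sigma_k^2+b\sigma_k^4+O(s_k^4e_k)\,.
\end{gather*}
\end{proposition}

\begin{proof}
We drop the index $k$. The truncation error $F-F^\flat$ is locally bounded by a multiple of $\|F\|^4$. So in $L^8$, locally,
\[
F^\sharp=\cR_1F+\cR_2(F,F)+\cR_3(F,F,F)+O(s^4)\,,\qquad\bar F=O(s^2)\,.
\]
Below, $\mathcal U,\mathcal U',\dots$ denote bounded multilinear maps, Lipschitz in $\nu$. They come from expressing moments through cumulants. Since $m(\cR_1\bar F)=m(\bar F)=0$,
\begin{equation}\label{eq:m}
m=m\big(\E\cR_2(W,W)\big)+O(s^3)=\mathcal U(\kappa_2)+O(s^3)\,.
\end{equation}
In $F^\sharp[0]$, the term $2\cR_2(\bar F,W)[0]$ equals $\mathrm D(S\bar F)[0](\partial\,\Gamma_\nu*Sa)$. By translation invariance this is a total derivative, so it does not contribute to $D$. Hence
\begin{equation}\label{eq:D}
D(F^\sharp[0],F^\sharp[0])=\sigma_k^2+\mathcal U'(\kappa_3)+\mathcal U''(\kappa_2,\kappa_2)+O(\|\kappa_4\|+s^5)\,.
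\end{equation}
In particular $\sigma_{k+1}^2-\sigma_k^2=O(s^3)$, and also $\nu_{k+1}-\nu_k=O(s^2)$. Denoting the next step by a prime,
\begin{gather*}
\kappa_2'=\cR_1^{\otimes2}\kappa_2+O(s^3)\,,\qquad\kappa_4'=\cR_1^{\otimes4}\kappa_4+O(s^5)\,,\\
\kappa_3'=\cR_1^{\otimes3}\kappa_3+\mathcal U'''(\kappa_2,\kappa_2)+O(\|\kappa_4\|+s^5)\,.
\end{gather*}
The initial force is Gaussian, so Lemma~\ref{lem:contr} gives $\kappa_4=O(s^5)$. The same lemma provides unique kernels $\kappa_2^*(\nu)$ and $\kappa_3^*(\nu)$, Lipschitz in $\nu$, with
\[
\kappa_2^*=\cR_1^{\otimes2}\kappa_2^*\,,\qquad D(\kappa_2^*)=1\,,\qquad\kappa_3^*=\cR_1^{\otimes3}\kappa_3^*+\mathcal U'''(\kappa_2^*,\kappa_2^*)\,.
\]
The difference $\kappa_2-\sigma_k^2\kappa_2^*(\nu_k)$ is annihilated by $D$. At each step it is therefore halved, up to $O(s^3)$, and so it is $O(s^2e_k)$. Inserting this in the recursion for $\kappa_3$ gives $\kappa_3-\sigma_k^4\kappa_3^*=O(s^4e_k)$. Now \eqref{eq:m} and \eqref{eq:D} yield $b_0$, $b_1$ and $b$.

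For $Z$, note that $\cQ_1(\bar F)\bar Y[0]=0$, because $\bar F[0]=0$. Thus
\[
(Z_{k+1}/Z_k-1)I=\E\big[\cQ_1(W)V+\cQ_2(W,W)\bar Y\big][0]+O(s^3)\,.
\]
Moreover, $V'=\cQ(0)V+\cQ_1(W)\bar Y+O(s^2)$ in $L^2$. Since $\|\cQ(0)_{zy}\|\leq CL^{-4}$, the operator $\cR_1\otimes\cQ(0)$ contracts kernels by the factor $CL^{-2}+C_L\eta$. As for $\kappa_3$, the covariance of $W$ and $V$ is therefore $\sigma_k^2$ times a fixed kernel, up to $O(s^2e_k)$. Together with $\bar Y=Y_*+O(e_k)$, this yields $b_Z$.
\end{proof}

\subsection{The one-loop coefficients}\label{sec:44}

\begin{proposition}\label{prop:loop}
We have $b_0=b_1=0$, $b=\beta\nu^{-1}\log L$ and $b_Z=-\gamma b$.
\end{proposition}

\begin{proof}
Fix $\nu$. Apply $\cR$ and $\cQ$ to $(\sigma\xi,I)$ $M$ times, as formal power series in $\sigma$, without truncating and without removing $m$. The coefficients are local polynomials in $\xi$. Their leading moments obey the recursions of the previous proof without error terms, and so approach the same fixed points geometrically. Hence the leading coefficients of $m(\E F_M)$, $\sigma_M^2-\sigma^2$ and $Z_M-1$ are $M(b_0,b_1)$, $Mb$ and $Mb_Z$, up to $O(1)$. We compute them in a second way.

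Undo the rescalings, which do not affect $m$, $D$ or $Z$, and put $R=L^M$. The $M$ substitutions compose to a single one, with $e^v=e^{v_M}\cdots e^{v_1}$. By \eqref{eq:exact},
\begin{equation}\label{eq:FM}
F_M[A]=\sigma\xi-(A_0^v-A_0)+\nu\,\partial_i(A_i^v-A_i)\,.
\end{equation}
Write $v=\sigma(w+w'+O(A^2))+O(\sigma^2)$, where $w$ is independent of $A$ and $w'$ is linear in $A$. Iterating \eqref{eq:R1} gives, in the notation of Appendix~\ref{app},
\begin{gather*}
w=\sum_{j\leq M}w_j=\Gamma_{(0,M]}*\xi\,,\qquad w_j=\Gamma_{(j-1,j]}*\varphi_{(0,j-1]}*\xi\,,\\
w'=\sum_{j<M}\Gamma_{(j,M]}*\big(\nu\,\partial_i[A_i,w_j]-[A_0,w_j]\big)\,.
\end{gather*}

Each expectation needed below is an integral over frequencies $\bq=(\omega,\bk)$. Apart from cutoffs, the integrand is homogeneous of degree $-4$, or else odd in $\bk$. Let $\hat G_\nu=(i\omega+\nu|\bk|^2)^{-1}$. We use Lemma~\ref{lem:kernel} to compare $\hat\Gamma_{(j,M]}$ and its $\bk$-gradient with those of $\hat G_\nu$. For $R|\bq|\geq1$, the relative error is $O((R|\bq|)^{-1})$. For $R|\bq|\leq1$, the bounds for $\hat G_\nu$ improve by a factor $O(R|\bq|)$.

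The multipliers of the $w_j$ are absolutely summable, with sum $O(|\hat G_\nu|)$. That of $w_M$ is $O(|\hat G_\nu|(R|\bq|)^{-1})$. So up to $O(1)$, we may replace each $\Gamma_{(j,M]}$ by $G_\nu$, replace $\xi$ by white noise, and integrate over $1/R\leq|\bq|\leq1$. We omit $O(1)$ terms from now on.

Set $\tau=\nu|\bk|^2\hat G_\nu$, so that $i\omega\hat G_\nu=1-\tau$. For a symbol $H$ of degree zero, define $\langle H\rangle$ by
\[
\int_{1/R\leq|\bq|\leq1}H\,|\hat G_\nu|^2\frac{d\bq}{(2\pi)^3}=\Lambda\langle H\rangle\,,\qquad\Lambda=\frac{\log R}{4\pi\nu}\,.
\]
By homogeneity, $\langle H\rangle$ can be evaluated on $\{|\bk|=1\}$. A residue in $\omega$ then gives $\langle\tau^l\rangle=2^{-l}$. For an orthonormal basis $(E_a)$ of $\g$ we have $\sum_aE_a^2=-(n-1)I$ and $\sum_a[E_a,[P,E_a]]=c_nP$, where $c_n=2(n-2)$.

\emph{The field strength.} At $A=0$ we have $Z_MI=\E e^v$ and $\E v=0$. So the coefficient of $\sigma^2$ in $Z_M$ is $-\frac12(n-1)\Lambda$. This gives $b_Z=-(n-1)\log L/(8\pi\nu)$.

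\emph{The noise.} By \eqref{eq:gauge} and \eqref{eq:FM}, modulo total derivatives,
\[
F_M[0]=\sigma\xi+\tfrac12\sigma^2[w,\partial_tw]+\sigma^3\Xi+O(\sigma^4)\,,
\]
where $\Xi$ is cubic in $\xi$. Since $\Gamma_\nu$ annihilates constants, $v$ does not change when a constant is added to $\xi$, and neither does $\Xi$. Gaussian integration by parts then gives $D(\xi,\Xi)=0$. By Wick's theorem, the coefficient of $\sigma^4$ in $\sigma_M^2$ is
\[
\tfrac14\cdot2c_n\Lambda\langle|1-\tau|^2\rangle=\tfrac14c_n\Lambda\,,
\]
where we used $|1-\tau|^2=1-\operatorname{Re}\tau$. This gives $b=(n-2)\log L/(8\pi\nu)$.

\emph{The drift.} The part of $\E(A_\mu^v-A_\mu)$ that is of order $\sigma^2$ and linear in $A$ is $\partial_\mu\Upsilon+J_\mu$, where
\[
J_\mu=\tfrac12\E[[A_\mu,w],w]-\E[w,\partial_\mu w']=-\tfrac12c_n\Lambda A_\mu-\E[w,\partial_\mu w']\,.
\]
Here $\Upsilon$ is a local, translation invariant, linear function of $A$. It contributes $-\cL_\nu\Upsilon$ to \eqref{eq:FM}, which vanishes on the connections of Lemma~\ref{lem:marg}. So we must evaluate $\nu\,\partial_iJ_i-J_0$ on them. Let $P\in\g$.

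If $A_0=P$ and $A_i=0$, then $w'=-[P,G_\nu*w]$. The $J_i$ are constant, and
\[
J_0=c_n\Lambda\big(-\tfrac12+\langle1-\tau\rangle\big)P=0\,.
\]
Hence $b_0=0$.

If $A_0=0$ and $A_i=\frac12x_iP$, then $w'=\frac\nu2[P,\,x_i\,\partial_iG_\nu*w+H*w]$, where $\hat H=\partial_{\bk_i}(\bk_i\hat G_\nu)=2(1-\tau)\hat G_\nu$. Terms that are odd in $\bk$ vanish, which leaves
\[
J_0=-\nu c_n\Lambda\langle(1-\tau)^2\rangle P=-\tfrac\nu4c_n\Lambda P\,,\qquad J_i=c_n\Lambda\big(-\tfrac14+\tfrac14\langle\tau\rangle\big)x_iP=-\tfrac18c_n\Lambda\,x_iP\,.
\]
Thus $\nu\,\partial_iJ_i=J_0$, and $b_1=0$.
\end{proof}

\subsection{Post-processing}\label{sec:45}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
As long as the standing assumptions hold, Propositions~\ref{prop:flow} and~\ref{prop:loop} give
\[
\sigma_{k+1}^2=\sigma_k^2+\beta\nu_k^{-1}(\log L)\,\sigma_k^4+O(s_k^4e_k)\,,\qquad\nu_{k+1}-\nu_k=O(s_k^2e_k)\,.
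\]
Let $\sigma_*$ be small. During a bounded number of initial steps, $\sigma_k^2=\sigma^2+O(\sigma^4)$. After these, induction gives $s_k\leq2\sigma_k$ and $\sigma_{k+1}^2-\sigma_k^2\gtrsim\sigma_k^4$.

It follows that $\sum_{j<k}\sigma_j^3\lesssim\sigma_k$, and hence $\sum_{j<k}s_j^2e_j\lesssim\sigma_k$. So $\nu_k=1+O(\sigma_k)$. The standing assumptions therefore persist up to $K$, which is finite. The recursion for $\sigma_k^{-2}$ follows. Finally,
\[
\log(Z_{k+1}/Z_k)=-\gamma\log(\sigma_{k+1}^2/\sigma_k^2)+O(s_k^2e_k)\,,
\]
and summing gives the formula for $Z_k$. Parts (a) and (b) follow from \eqref{eq:ind}, \eqref{eq:tail} and Section~\ref{sec:42}.
\end{proof}

\section{Construction of the non-stationary effective force}\label{sec:5}

As in \cite{Duc21,CF24}, we use that $F_k^+$ differs from the stationary force only in a thin layer.

\begin{proof}[Proof of Theorem~\ref{thm:layer}]
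We prove \eqref{eq:ind} for $F_k^+=\bar F_k^++W_k^+$, with a larger constant $\Theta_+=C\Theta$. By \eqref{eq:support},
\[
F_k^+=\theta F_k+X_k\,,
\]
where $X_k$ is supported in $\{-1\leq t\leq10\}$. Only $CL^2$ cells of this layer contribute to $\chi_z\cT X_k$. The proof of Proposition~\ref{prop:mom} used stationarity in two places, and we replace each of them.

The first is the bound on the mean. Conjugation invariance still gives $\E X_k[0]=0$. So each cell has weight $CL^{-3}$ by \eqref{eq:cell}, and $\|\cT\E X_k\|\leq CL^{-1}\|\E X_k\|$. Since $\bar F_k$ and $m$ are $O(s_k^2)$,
\[
\|\bar F_{k+1}^+\|\leq C(L^{-1}+C_L\eta)\|\bar F_k^+\|+O(s_k^2)\,.
\]

The second is the bound on $\phi(\chi_z\cT W_k)$ in Steps 2 and 3. We apply Lemma~\ref{lem:sum}(a), with weights $CL^{-2}$, to $\theta W_k$ over $CL^4$ cells and to $X_k-\E X_k$ over $CL^2$ cells. This gives
\[
\|\phi(\chi_z\cT W_k^+)\|_{L^p}\leq\big(C\Theta+CL^{-1}\Theta_+\big)s_k\sqrt p\,.
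\]
The bound \eqref{eq:q}, the estimate for $\cR_1-\cT$ and Step 4 are unchanged. Multiplication by $\theta$ costs a factor $C$. The induction thus closes with $\Theta_+=C\Theta$, for $L$ large and $\eta$ small. Markov's inequality gives the tail bound, after $c_1$ is decreased by a factor independent of $n$.
\end{proof}

\appendix
\section{The regularizing kernels and two moment inequalities}\label{app}

Let $G_\nu(t,x)=G(\nu t,x)$. For $l\leq j$ we set
\[
\varphi_{(l,j]}=\varphi_\nu^{L^j}*\cdots*\varphi_\nu^{L^{l+1}}\,,\qquad\Gamma_{(l,j]}=G_\nu*(\delta-\varphi_{(l,j]})\,,
\]
with $\varphi_{(j,j]}=\delta$. The kernel $\Gamma_{(j-1,j]}$ is $\Gamma_\nu$ at scale $L^j$. By telescoping, $\Gamma_{(l,j]}=\sum_{l<h\leq j}\Gamma_{(h-1,h]}*\varphi_{(l,h-1]}$.

\begin{lemma}\label{lem:kernel}
For $\nu_1,\dots,\nu_M\in[\frac12,2]$, the function $\varphi_{\nu_M}*\varphi_{\nu_{M-1}}^{1/L}*\cdots*\varphi_{\nu_1}^{L^{1-M}}$ has integral one and is supported in $B_2$. Its derivatives of each order are bounded independently of $M$, of $L\geq2$ and of the $\nu_j$.
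\end{lemma}

\begin{proof}
We have $|\hat\varphi_\nu(\bq)|\leq1+C\min(|\bq|,1)$. So the Fourier transforms of all factors but the first have a product bounded by $C(1+|\bq|)^C$. The transform of the first factor decays rapidly.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $X_1,\dots,X_N$ be independent and centred, and let $p$ be even.
\begin{enumerate}
\item[(a)] Suppose the $X_j$ are scalar and $\|X_j\|_{L^l}\leq c\sqrt l+c'l$ for all even $l\leq p$. Then
\[
\Big\|\sum X_j\Big\|_{L^p}\leq C\big((c+c')\sqrt{Np}+c'p\big)\,.
\]
\item[(b)] Suppose the $X_j$ take values in a Hilbert space. Then
\[
\Big\|\sum X_j\Big\|_{L^p}\leq C\big(\sqrt{Np}\,\max_j\|X_j\|_{L^2}+pN^{1/p}\max_j\|X_j\|_{L^p}\big)\,.
\]
\end{enumerate}
Both bounds also hold for the integral of a finite range field over $N$ unit cells.
\end{lemma}

\begin{proof}
For (a), symmetrize and expand the $p$-th power. Only even moments of order at most $p$ occur. They are dominated by those of $C(c\,\mathsf g_j+c'\mathsf e_j)$, where the $\mathsf g_j$ are standard Gaussian and the $\mathsf e_j$ symmetric exponential variables, all independent. For these variables the bound is Bernstein's inequality. Part (b) is the Rosenthal inequality in the form of \cite[Theorem~4.1]{Pin94}. For a field, split the cells into $C$ independent families.
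\end{proof}

\end{document}
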